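\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,array}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\bx}{\mathbf x}
\newcommand{\eps}{\epsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\bE}{\mathbb E}
\newcommand{\bH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Div}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Instability of fully localized solitary waves on deep water]{Instability of three-dimensional fully localized gravity-capillary solitary waves on deep water}
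\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the small fully localized solitary waves of the three-dimensional gravity-capillary water wave problem in infinite depth.
Their envelope is the ground state of a mass-critical nonlinear Schr\"odinger equation, which has no unstable eigenvalue.
We reduce both the profile equation and the eigenvalue problem to frequencies near the critical one, and show that the mean flow beneath the wave breaks this degeneracy.
A wave of amplitude $\eps$ has a real unstable eigenvalue of size $\eps^{5/2}$, with an explicit constant.
We then prove that these waves are orbitally unstable for the full nonlinear equations.
\end{abstract}

\maketitle

\section{Introduction}\label{s:Intro}

We study irrotational waves on a three-dimensional ideal fluid of infinite depth, driven by gravity and surface tension.
Write $\bx=(x,y)$ for the horizontal variables and $z$ for the vertical one.
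The fluid fills the region $z<\eta(t,\bx)$, and its velocity potential $\phi$ satisfies
\[
\Delta_{\bx,z}\phi=0\quad\text{for } z<\eta,\qquad \nabla_{\bx,z}\phi\to0\quad\text{as } z\to-\infty .
\]
At $z=\eta$ the kinematic and dynamic conditions read
\[
\eta_t=\phi_z-\nabla\eta\cdot\nabla\phi,\qquad
\phi_t+\frac12|\nabla_{\bx,z}\phi|^2+g\eta=\sigma\Div\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}},
\]
where $\nabla=\nabla_\bx$.
Both $g$ and $\sigma$ are positive, and we choose units in which $g=\sigma=1$.

Let $\psi$ be the trace of $\phi$ on the surface, and let $G(\eta)\psi=(\phi_z-\nabla\eta\cdot\nabla\phi)|_{z=\eta}$ be the Dirichlet-Neumann operator.
The pair $u=(\eta,\psi)$ solves the Zakharov-Craig-Sulem system \cite{CS,Lannes}
\begin{equation}\label{e:WW}
\left\{
\begin{aligned}
\eta_t&=G(\eta)\psi,\\
\psi_t&=-\eta+\Div\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}-\frac12|\nabla\psi|^2+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)} .
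\end{aligned}\right.
\end{equation}
It conserves the energy and the momentum
\[
\mathcal E=\int\frac12\psi G(\eta)\psi+\frac12\eta^2+\sqrt{1+|\nabla\eta|^2}-1\,d\bx,\qquad \mathcal P=\int\eta\psi_x\,d\bx .
\]
We fix $s>3$ throughout and write
\[
\bH^s=H^{s+\frac12}(\R^2)\times H^s(\R^2),\qquad \bE=H^1(\R^2)\times\dot H^{\frac12}(\R^2).
\]
By Alazard-Burq-Zuily \cite{ABZ}, data in $\bH^s$ generate a unique solution of \eqref{e:WW} that is continuous in $\bH^s$. It can be continued as long as its $\bH^s$ norm stays bounded; see also de Poyferr\'e-Nguyen \cite{dPN}.

A \emph{fully localized solitary wave} is a solution
\[
u(t,x,y)=u_c(x-ct,y),\qquad 0\ne u_c\in\bH^s .
\]
Such waves were computed by P\u ar\u au-Vanden-Broeck-Cooker \cite{PVC} and Kim-Akylas \cite{KA}, and were produced in the laboratory by Diorio-Cho-Duncan-Akylas \cite{DCDA}.
In finite depth their existence was proved by Groves-Sun \cite{GS} and Buffoni-Groves-Sun-Wahl\'en \cite{BGSW} for strong surface tension, and by Buffoni-Groves-Wahl\'en \cite{BGW1} for weak surface tension.
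In infinite depth, Buffoni-Groves-Wahl\'en \cite{BGW2} obtained a wave of elevation and a wave of depression at each velocity slightly below $\sqrt2$.

This article asks whether the deep water waves are stable.
The usual notion for water waves is \emph{conditional energetic stability} \cite{Mielke}: solutions that start near the wave stay near its translates in $\bE$ for as long as they obey a bound in a stronger norm.
Table \ref{table:1} lists the closest rigorous results that we know of.
In \cite{Buffoni,GW,BGSW}, the stable object is a set of constrained minimizers.

\begin{table}[htb]
\centering
\caption{Stability/instability of small gravity-capillary solitary waves}\label{table:1}
\begin{tabular}{|c|c|c|c|}
\hline \textbf{Wave}&\textbf{Depth}&\textbf{Perturbation}&\textbf{Result}\\
\hline Line&Finite&2D&Stable \cite{Mielke,Buffoni}\\
\hline Line&Infinite&2D&Stable \cite{GW}\\
\hline Line&Finite, strong tension&3D&Unstable \cite{RT}\\
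\hline Line&Finite, weak tension&3D&Linearly unstable \cite{GSW}\\
\hline Fully localized&Finite, strong tension&3D&Stable \cite{BGSW}\\
\hline Fully localized&Infinite&3D&Unstable (proved here)\\
\hline
\end{tabular}
\end{table}

For the last row, the computations of Akers-Milewski \cite{AM} and Wang-Milewski \cite{WM} on truncated models indicate that small waves are unstable, while larger depression waves are stable.
To our knowledge, neither stability nor instability has been proved for the small waves.

The dispersion relation explains the difficulty.
The steady problem, linearized at the flat surface, has the symbol
\begin{equation}\label{e:ell}
\ell(\xi)=1+|\xi|^2-c^2\frac{\xi_1^2}{|\xi|}
=(|\xi|-1)^2+\frac{2\xi_2^2}{|\xi|}+(2-c^2)\frac{\xi_1^2}{|\xi|}.
\end{equation}
When $c^2=2$ it vanishes only at $\pm e_1=(\pm1,0)$.
For $c^2=2-\eps^2$ the solitary waves are wave packets, and their envelope is close to the positive solution $Q$ of the stationary nonlinear Schr\"odinger (NLS) equation
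\begin{equation}\label{e:NLS}
Q-Q_{xx}-2Q_{yy}=\frac{11}2Q^3,
\end{equation}
which is a Schwartz function of $(x,y)$ depending only on $x^2+y^2/2$.
The cubic NLS equation in the plane is mass-critical.
Its linearization at $Q$ has no unstable eigenvalue, but it has a Jordan block of length four at the origin \cite{Weinstein}.
A perturbation may split off either a real or an imaginary pair of eigenvalues, so the NLS limit alone does not decide stability.

In deep water, the leading perturbation that matters is the nonlocal mean flow term found by Dysthe \cite{Dysthe} and, with surface tension, by Hogan \cite{Hogan}.
It has a definite sign, and we show that it produces a real pair.
Define the positive constants
\[
\kappa_1=\int\Big(x^2+\frac{y^2}2\Big)Q^2\,d\bx,\qquad \kappa_2=\big\||D|^{-\frac12}\partial_x(Q^2)\big\|_{L^2}^2 .
\]

\begin{theorem}\label{t:Linear}
Let $\eps>0$ be small and $c=\sqrt{2-\eps^2}$.
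Let $u_c=(\eta_c,\psi_c)$ be either of the two fully localized solitary waves of Proposition \ref{p:Existence}, for which
\begin{equation}\label{e:Profile}
\eta_c(\bx)=\pm2\eps Q(\eps\bx)\cos x+O_{L^\infty}(\eps^2).
\end{equation}
In the frame moving with the wave, the linearization of \eqref{e:WW} at $u_c$ has a solution $e^{\lambda t}w$ with $0\neq w\in\bE$ and real
\[
\lambda=\Big(\sqrt{3\kappa_2/\kappa_1}+o(1)\Big)\eps^{\frac52}\qquad\text{as }\eps\to0 .
\]
\end{theorem}

The second result shows that conditional energetic stability fails.

\begin{theorem}\label{t:Nonlinear}
Let $u_c$ be as in Theorem \ref{t:Linear}.
There is $w^0\in C_c^\infty(\R^2;\R^2)$ with the following property.
For every $R>0$ there is $\delta_0>0$ such that, for all $0<\delta<\delta_0$, the solution of \eqref{e:WW} with data $u_c+\delta w^0$ satisfies, at some finite time $t\geq0$,
\[
\|u(t)\|_{\bH^s}>R\qquad\text{or}\qquad \inf_{X\in\R^2}\|u(t,\cdot+X)-u_c\|_{\bE}>\delta_0 .
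\]
In particular, $u_c$ is orbitally unstable in $\bH^s$.
\end{theorem}

\begin{remark}
Some comments on these statements follow.
\begin{enumerate}
\item The existence of waves with the leading-order profile \eqref{e:Profile} is due to \cite{BGW2}. We construct them again because we need one more order in $\eps$, together with derivatives in $c$.
\item Proposition \ref{p:Action} gives $\mathcal E(u_c)=4\|Q\|_{L^2}^2-24\kappa_2\eps+O(\eps^{3/2})$. Thus the energy decreases as the amplitude grows, in agreement with the computations in \cite{WM}.
\item The Hessian of $\mathcal E-c\mathcal P$ has an additional almost neutral direction, which slides the envelope over the carrier wave. We do not know its sign, so the spectral hypotheses of Grillakis-Shatah-Strauss \cite{GSS} and Varholm-Wahl\'en-Walsh \cite{VWW} are not available. Our proof does not need this sign, and it treats elevation and depression waves together.
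\item The number $\delta_0$ depends on $\eps$. We make no claim about the solution after it leaves the neighbourhood of the wave.
\end{enumerate}
\end{remark}

Our starting point is the method by which Rowan-Wan \cite{RW}, following Groves \cite{Groves}, construct two-dimensional solitary waves with constant vorticity.
One splits the profile into a part with frequencies near the critical one and a remainder, solves for the remainder, and treats the rescaled equation as a perturbation of the NLS equation.
The existence proof in \cite{BGW2} is of the same type.
Here the reduction is applied to the eigenvalue problem as well.
Holomorphic coordinates are not available in three dimensions. We use instead a power series for $G(\eta)^{-1}$ in norms based on the Wiener algebra, in which no power of $\eps$ is lost.

The link between the slope of the momentum and eigenvalues that leave a degenerate Jordan block is known for Schr\"odinger equations; see Comech-Pelinovsky \cite{CP}, and Fibich-Wang \cite{FW} for stability under perturbations of the critical case.
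For the step from linear to nonlinear instability, Rousset-Tzvetkov \cite{RT} build approximate solutions of high order.
We use a compactness argument, in which the conservation laws take the place of estimates for differences of solutions.

In Section \ref{s:Equations} we derive the profile equation and write the eigenvalue problem as a quadratic pencil.
Section \ref{s:Fun} sets up the function spaces and removes the noncritical frequencies.
In Section \ref{s:Envelope} we compute the mean flow term, solve the envelope equation, and expand the action.
Section \ref{s:Eigen} reduces the eigenvalue problem to a $2\times2$ determinant and proves Theorem \ref{t:Linear}.
Theorem \ref{t:Nonlinear} is proved in Section \ref{s:Nonlinear}.

\section{The derivation of the profile equation and the eigenvalue problem}\label{s:Equations}

We write $\jp{\xi}=(1+|\xi|^2)^{1/2}$ and
\[
\|f\|_{r,p}=\|\jp\xi^r\hat f\|_{L^p},\qquad p=1,2 .
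\]
The bracket $\jp{\cdot,\cdot}$ is the real $L^2$ pairing.
An \emph{$n$-linear multiplier} with symbol $b$ sends $(f_1,\dots,f_n)$ to the function with Fourier transform
\[
\int_{\xi^1+\dots+\xi^n=\xi}b(\xi^1,\dots,\xi^n)\hat f_1(\xi^1)\cdots\hat f_n(\xi^n).
\]
We call an operator $\mathcal B(\eta)$ \emph{admissible} if $\mathcal B(\eta)f=\sum_{n\ge1}\mathcal B_n(\eta,\dots,\eta,f)$, where $\mathcal B_n$ is an $(n+1)$-linear multiplier with symbol bounded by $C^n\jp{\xi^1}\cdots\jp{\xi^n}$.
By Young's inequality, such an operator has norm $O(\|\eta\|_{1,1})$ on $L^2$ when $\|\eta\|_{1,1}$ is small.

The analyticity of $G$ is classical \cite{Lannes}.
The following version keeps track of the low frequencies.

\begin{lemma}\label{l:DN}
Let $\Lambda=|D|\jp D^{-1/2}$.
There are admissible operators $\mathcal B,\mathcal R$ such that, for $\|\eta\|_{1,1}$ small,
\begin{equation}\label{e:DN}
G(\eta)=|D|+\Lambda\mathcal B(\eta)\Lambda,\qquad
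G(\eta)^{-1}=|D|^{-1}+\jp D^{-\frac12}\mathcal R(\eta)\jp D^{-\frac12}.
\end{equation}
\end{lemma}

\begin{proof}
Map the half-space $z<0$ onto the fluid by $(\bx,z)\mapsto(\bx,z+e^z\eta)$.
In this proof $\nabla\phi$ denotes the full gradient.
The Dirichlet integral becomes $\int(I+e^z\mathbf A)\nabla\phi\cdot\nabla\phi$, where
\[
I+e^z\mathbf A=\begin{pmatrix}(1+e^z\eta)I&-e^z\nabla\eta\\-e^z\nabla\eta^T&\dfrac{1+e^{2z}|\nabla\eta|^2}{1+e^z\eta}\end{pmatrix}.
\]
Thus $\mathbf A$ is a power series in $(\eta,\nabla\eta)$ without constant term, with coefficients bounded in $z$.

Let $\Pi$ be the orthogonal projection of $L^2$ onto gradients of functions that vanish at $z=0$.
After a Fourier transform in $\bx$, it acts at each frequency as an orthogonal projection on $L^2_z$.
Let $\phi$ be the potential with trace $f$, and put $\phi_f=e^{z|D|}f$. Then
\[
\nabla\phi=\nabla\phi_f-\Pi e^z\mathbf A\nabla\phi,\qquad
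\jp{G(\eta)f,g}=\jp{|D|f,g}+\int e^z\mathbf A\nabla\phi\cdot\nabla\phi_g .
\]
The $L^2_z$ norm of $e^{z/2}(i\xi,|\xi|)e^{z|\xi|}$ is at most $C|\xi|\jp\xi^{-1/2}$.
Hence $e^{z/2}\nabla\phi_f=\mathbf K\Lambda f$, where $\mathbf K$ is a Fourier multiplier with bounded $L^2_z$-valued symbol.
The first formula follows with
\[
\mathcal B=\mathbf K^*\mathbf A\big(I+e^{z/2}\Pi e^{z/2}\mathbf A\big)^{-1}\mathbf K .
\]
The part of degree $n$ of this series is a sum of at most $C^n$ compositions of bounded multipliers with $n$ multiplications by $\eta$ or $\nabla\eta$. So $\mathcal B$ is admissible.
The second formula holds with $\mathcal R=-\mathcal B(I+|D|\jp D^{-1}\mathcal B)^{-1}$, which is admissible as well.
\end{proof}

Put $\cH=\mathcal E-c\mathcal P$ and $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.
In the frame moving with velocity $c$, the system \eqref{e:WW} is $u_t=J\cH'(u)$, and solitary waves are critical points of $\cH$.
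The variation in $\psi$ gives
\begin{equation}\label{e:psi}
\psi=-cG(\eta)^{-1}\eta_x .
\end{equation}
It remains to find critical points of
\[
\cJ(\eta)=\int\frac12\eta^2+\sqrt{1+|\nabla\eta|^2}-1\,d\bx-\frac{c^2}2\jp{\eta_x,G(\eta)^{-1}\eta_x}.
\]
With $\psi$ given by \eqref{e:psi}, the profile equation is
\begin{equation}\label{e:ProfileEq}
\cJ'(\eta)=\eta-\Div\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}-c\psi_x+\frac12|\nabla\psi|^2-\frac{(\nabla\eta\cdot\nabla\psi-c\eta_x)^2}{2(1+|\nabla\eta|^2)}=0 .
\end{equation}

By Lemma \ref{l:DN}, the part of degree $n$ of $\nabla\psi$ has a symbol bounded by $C^n\max_j\jp{\xi^j}^{1/2}\prod_j\jp{\xi^j}$. Therefore
\[
\cJ'(\eta)=\ell(D)\eta+N(\eta),\qquad N(\eta)=\sum_{n\ge2}N_n(\eta,\dots,\eta),
\]
where $N_n$ is an $n$-linear multiplier, affine in $c^2$, with symbol bounded by $C^n\max_j\jp{\xi^j}\prod_j\jp{\xi^j}$.
For $r\ge2$, $p\in\{1,2\}$ and any $j$, Young's inequality gives
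\begin{equation}\label{e:Nbound}
\|N_n(f_1,\dots,f_n)\|_{r-2,p}\le C_r^n\|f_j\|_{r,p}\prod_{i\ne j}\|f_i\|_{r,1}.
\end{equation}

We turn to the linearization. At a point $u=(\eta,\psi)$, write $G=G(\eta)$ and set
\[
B=\frac{G\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta,\qquad \mathbf v=V-ce_1,
\]
\[
Th=\Div(\mathbf vh),\qquad \mathcal Ah=(1+\mathbf v\cdot\nabla B)h-\Div(\mathbf S\nabla h),\qquad
\mathbf S=\frac{(1+|\nabla\eta|^2)I-\nabla\eta\otimes\nabla\eta}{(1+|\nabla\eta|^2)^{3/2}} .
\]
The shape derivative formula \cite{Lannes} is $dG[h]\psi=-G(Bh)-\Div(Vh)$.
It shows that the second variation of $\frac12\jp{\psi,G\psi}$ in the direction $w=(h,w_2)$ equals
\[
\jp{G\varphi,\varphi}+\int2hV\cdot\nabla w_2+B(\Div V)h^2\,d\bx,\qquad \varphi:=w_2-Bh .
\]
Adding the other terms of $\cH$ and integrating by parts, we find
\begin{equation}\label{e:Hessian}
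\jp{\cH''(u)w,w}=\jp{\mathcal Ah,h}-2\jp{Th,\varphi}+\jp{G\varphi,\varphi}.
\end{equation}

The change of variables $w\mapsto(h,\varphi)$ preserves $J$.
At $u=u_c$, the eigenvalue problem $J\cH''w=\lambda w$ is therefore
\[
(\lambda+T)h=G\varphi,\qquad(\lambda-T^*)\varphi+\mathcal Ah=0 .
\]
Eliminating $\varphi$ gives
\begin{equation}\label{e:Pencil}
P_\lambda h:=(L+\lambda\Gamma+\lambda^2M)h=0,
\end{equation}
where
\[
M=G^{-1},\qquad \Gamma=MT-T^*M,\qquad L=\mathcal A-T^*MT=\cJ''(\eta_c).
\]
We regard these operators as bilinear forms, and write $L(h,k)=\jp{Lh,k}$, and so on.
The form $L$ is symmetric and bounded on $H^1$.
By \eqref{e:DN}, $MT$ maps $H^1$ to $L^2$, so $\Gamma$ is antisymmetric and bounded on $H^1$.
Also $M(h,h)\approx\|h\|_{\dot H^{-1/2}}^2$.
A nonzero weak solution of \eqref{e:Pencil} in
\[
\mathcal V=H^1\cap\dot H^{-\frac12}
\]
gives an eigenfunction $w\in\bE$, through $\varphi=M(\lambda+T)h$.

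\begin{lemma}\label{l:Identities}
Along a differentiable family of small solitary waves,
\[
L\partial_x\eta_c=0,\qquad L\partial_c\eta_c=\Gamma\partial_x\eta_c .
\]
\end{lemma}

\begin{proof}
For $w=\partial_xu_c$ we have $\cH''w=0$ and $\varphi=V_1$.
This gives $V_1=MT\partial_x\eta_c$ and the first identity.
For $w=\partial_cu_c$ we have $\cH''w=\mathcal P'(u_c)$, that is,
\[
G\varphi-Th=-\partial_x\eta_c,\qquad \mathcal Ah-T^*\varphi=V_1 .
\]
Eliminating $\varphi$ gives the second identity.
\end{proof}

\section{Function spaces and reduction of the profile equation}\label{s:Fun}

To differentiate in the velocity while keeping the spatial scale fixed, we put
\[
c^2=2-\eps^2\omega,
\]
with $\omega$ near $1$. The waves of Theorem \ref{t:Linear} correspond to $\omega=1$.
Until the end of Section \ref{s:Eigen}, all constants are independent of $\eps$.

\subsection{Function spaces}
Fix $r=s+3$.
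For real profiles and complex envelopes we use, respectively, the spaces with norms
\[
\|\eta\|_{\cY^j}=\|\eta\|_{j,1}+\eps\|\eta\|_{j,2},\qquad \|\rho\|_{\cX^j}=\|\rho\|_{j,1}+\|\rho\|_{j,2}.
\]
Spaces of envelopes are regarded as real vector spaces, with the pairing $(f,g)=\Re\int f\bar g$.

Let $\Pi_1$ be the sharp Fourier projection onto the two discs of radius $\frac1{10}$ centred at $\pm e_1$, and let $\Pi_2=I-\Pi_1$.
Let $\chi_\eps$ be the sharp Fourier projection onto $|\eps\zeta|<\frac1{10}$.
The map
\[
(\iota\rho)(\bx)=\eps\rho(\eps\bx)e^{ix}+\eps\overline{\rho(\eps\bx)}e^{-ix}
\]
is an isomorphism from $\chi_\eps\cX^0$ onto $\Pi_1\cY^r$, and
\begin{equation}\label{e:iota}
\|\iota\rho\|_{\cY^r}\approx\eps\|\rho\|_{\cX^0},\qquad\jp{\iota f,\iota g}=2(f,g).
\end{equation}

\begin{definition}
A family of maps between real Banach spaces is $\cO(\eps^j)$ on a set if it extends holomorphically to a complex neighbourhood of that set, of size independent of $\eps$, and is bounded there by $C\eps^j$.
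The parameter $\omega$ counts as one of the variables.
\end{definition}

By Cauchy's estimates, each derivative of such a map is also $O(\eps^j)$.

It follows from \eqref{e:ell} that $\ell(\xi)\gtrsim\jp\xi^2$ outside the two discs.
Inside them we use the rescaled symbol $\ell_\eps(\zeta)=\eps^{-2}\ell(e_1+\eps\zeta)$.
For $|\eps\zeta|<\frac1{10}$, we have $\ell_\eps\approx\jp\zeta^2$, and Taylor's formula gives
\begin{equation}\label{e:elleps}
\ell_\eps(\zeta)=\ell_0(\zeta)+\eps\,\ell_{\rm odd}(\zeta)+O(\eps^2\jp\zeta^4),\qquad \ell_0(\zeta)=\omega+\zeta_1^2+2\zeta_2^2,
\end{equation}
where $\ell_{\rm odd}$ is an odd cubic polynomial.

\subsection{Removal of the noncritical frequencies}
Write $\eta=\eta_1+\eta_2$ with $\eta_j=\Pi_j\eta$.
The $\Pi_2$ component of \eqref{e:ProfileEq} is
\begin{equation}\label{e:eta2}
\eta_2=-\ell(D)^{-1}\Pi_2N(\eta_1+\eta_2).
\end{equation}
By \eqref{e:Nbound}, $N:\cY^r\to\cY^{r-2}$ is a convergent power series on a ball whose radius does not depend on $\eps$.
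The contraction principle gives a unique small solution $\eta_2(\eta_1)$ of \eqref{e:eta2}. It is a power series in $\eta_1$ on a fixed ball, and $\|\eta_2\|_{\cY^r}\lesssim\|\eta_1\|_{\cY^r}^2$.
For $\rho\in\chi_\eps\cX^0$, define
\[
\eta[\rho]=\iota\rho+\eta_2(\iota\rho),\qquad I_\eps(\rho)=\eps^{-2}\cJ(\eta[\rho]),\qquad\Phi_\eps(\rho)=\eps^{-2}\iota^{-1}\cJ'(\eta[\rho]).
\]
Then $dI_\eps(\rho)=2(\Phi_\eps(\rho),\cdot)$, and each zero of $\Phi_\eps$ gives a solution of \eqref{e:ProfileEq}.

Let $\cJ_n$ be the part of $\cJ$ of degree $n$, and write $N_2(\eta)$ for $N_2(\eta,\eta)=\cJ_3'(\eta)$. With all coefficients evaluated at $c^2=2$, set
\begin{equation}\label{e:Quartic}
K_\eps(\rho)=\eps^{-2}\Big(\cJ_4(\iota\rho)-\frac12\jp{N_2(\iota\rho),\ell(D)^{-1}N_2(\iota\rho)}\Big),
\end{equation}
and define $\mathcal C_\eps(\rho)\in\chi_\eps\cX^0$ by $dK_\eps(\rho)=2(\mathcal C_\eps(\rho),\cdot)$.

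\begin{proposition}\label{p:Reduction}
On bounded subsets of $\chi_\eps\cX^0$,
\begin{align}
I_\eps(\rho)&=(\ell_\eps(D)\rho,\rho)+K_\eps(\rho)+\cO(\eps^2),\label{e:Ired}\\
\Phi_\eps(\rho)&=\ell_\eps(D)\rho+\mathcal C_\eps(\rho)+R_\eps(\rho),\qquad R_\eps=\cO(\eps^2)\ \text{in }\cX^0.\label{e:Phired}
\end{align}
\end{proposition}

\begin{proof}
Expand $\Pi_1N(\eta_1+\eta_2(\eta_1))$ in powers of $\eta_1$.
Each term is a multilinear multiplier.
A sum of two or four frequencies from the two discs lies within $\frac4{10}$ of an even multiple of $e_1$, so it is outside both discs.
Hence the terms of degree two and four vanish, and only a cubic term and an error $O(\|\eta_1\|_{\cY^r}^5)$ remain.

Since $\cJ'(\eta_1+\eta_2(\eta_1))$ is the gradient of $\eta_1\mapsto\cJ(\eta_1+\eta_2(\eta_1))$, this functional consists of a quadratic term, a quartic term, and an error $O(\eps^{-2}\|\eta_1\|_{\cY^r}^6)$.
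The quartic term is the bracket in \eqref{e:Quartic}, because the quadratic part of $\eta_2$ is $-\ell(D)^{-1}N_2(\eta_1)$.
Replacing $c^2$ by $2$ in it changes its symbol by $O(\eps^2)$.
Now rescale by \eqref{e:iota}.
All these bounds hold in the complexified spaces as well.
\end{proof}

\section{The envelope equation and the mean flow}\label{s:Envelope}

We first compute the quartic term, including its correction of order $\eps$.

\begin{lemma}\label{l:Quartic}
Let $m(\xi)=\xi_1^2/|\xi|$. We have
\[
K_\eps(\rho)=\int_{\zeta^1+\zeta^2=\zeta^3+\zeta^4}q(\eps\zeta^1,\dots,\eps\zeta^4)\,\hat\rho(\zeta^1)\hat\rho(\zeta^2)\overline{\hat\rho(\zeta^3)}\,\overline{\hat\rho(\zeta^4)},
\]
where the measure is normalized so that $q=1$ gives $\int|\rho|^4$, and
\begin{equation}\label{e:q}
q(\theta)=-\frac{11}4+q_{\rm lin}(\theta)-4m(\theta^1-\theta^3)+O(|\theta|^2)
\end{equation}
for a linear function $q_{\rm lin}$.
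\end{lemma}

\begin{proof}
The terms of $G(\eta)$ of degree one and two are \cite{CS,Lannes}
\[
G_1=-\Div\eta\nabla-|D|\eta|D|,\qquad G_2=|D|\eta|D|\eta|D|-\tfrac12\big(|D|^2\eta^2|D|+|D|\eta^2|D|^2\big).
\]
Let $\psi_0=|D|^{-1}\eta_x$. The cubic and quartic parts of $\jp{\eta_x,G(\eta)^{-1}\eta_x}$ are
\[
-\jp{\psi_0,G_1\psi_0},\qquad \jp{G_1\psi_0,|D|^{-1}G_1\psi_0}-\jp{\psi_0,G_2\psi_0}.
\]
Put $\mathbf p=-\nabla\psi_0=\mathbf n(D)\eta$, where $\mathbf n(\xi)=\xi_1\xi/|\xi|$.
At $c^2=2$ we obtain
\begin{align*}
\cJ_3&=\int\eta(|\mathbf p|^2-\eta_x^2),\qquad N_2=|\mathbf p|^2-\eta_x^2+2\mathbf n(D)\cdot(\eta\mathbf p)+2(\eta\eta_x)_x,\\
\cJ_4&=-\frac18\int|\nabla\eta|^4-\big\||D|^{-\frac12}\Div(\eta\mathbf p)\big\|_{L^2}^2+2\int\eta\eta_x\Div(\eta\mathbf p)-\int\eta^2\eta_x|D|\eta_x .
\end{align*}

Insert $\eta=\iota\rho$.
Only products with two frequencies $e_1+\theta^1,e_1+\theta^2$ and two frequencies $-e_1-\theta^3,-e_1-\theta^4$ contribute.
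The symbols $\mathbf n$ and $|\xi|$ are smooth near $\pm e_1$ and $\pm2e_1$, and $\ell^{-1}$ is smooth near $\pm2e_1$.
So every contribution to $q$ is smooth, except for two in which a nonlocal operator acts near frequency zero.

The first comes from the second term of $\cJ_4$.
The low frequency part of $\eta\mathbf p$ has the bilinear symbol $\mathbf n(e_1+\theta^1)+\mathbf n(e_1+\theta^3)=2e_1+O(|\theta|)$, at the output frequency $\theta^1-\theta^3$.
It contributes $-4m(\theta^1-\theta^3)+O(|\theta|^2)$.

The second comes from the low frequency part of $N_2$.
The symbols of $|\mathbf p|^2$ and $\eta_x^2$ cancel at $\theta=0$, and the other two terms carry a factor of the output frequency.
So this part of $N_2$ has symbol $O(|\theta|)$. Since $\ell^{-1}$ is bounded near zero, it contributes $O(|\theta|^2)$.

To find $q(0)$, take $\eta=e^{ix}+e^{-ix}$, so that $\mathbf p=\eta e_1$, and replace integrals by mean values.
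The four terms of $\cJ_4$ give $-\frac34$, $-4$, $8$ and $-2$.
Also $N_2=2e^{2ix}+2e^{-2ix}$ and $\ell(2e_1)=1$, so the last term of \eqref{e:Quartic} gives $-4$.
The sum is $-\frac{11}4$.
\end{proof}

In particular, $\mathcal C_\eps$ commutes with translations of $\rho$.
Since $q=-\frac{11}4+O(|\theta|)$, Young's inequality gives, on bounded subsets of $\chi_\eps\cX^1$,
\begin{equation}\label{e:Cubic}
\begin{gathered}
\mathcal C_\eps(\rho)=-\tfrac{11}2\chi_\eps(|\rho|^2\rho)+\cO(\eps)\quad\text{in }\cX^0,\\
\big\|d\mathcal C_\eps(\rho)f+\tfrac{11}2\chi_\eps(2|\rho|^2f+\rho^2\bar f)\big\|_{L^2}\lesssim\eps\|f\|_{H^1}.
\end{gathered}
\end{equation}

The limiting equation $\ell_0(D)\rho=\frac{11}2|\rho|^2\rho$ is solved by $Q^\omega=\sqrt\omega\,Q(\sqrt\omega\,\cdot)$.
At $\omega=1$ its linearization is
\[
\mathcal Lf=\ell_0(D)f-\tfrac{11}2Q^2(2f+\bar f).
\]
We use the following nondegeneracy theorem of Weinstein and Kwong.

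\begin{proposition}[\cite{Weinstein,Kwong}, see also \cite{CGNT}]\label{p:Kernel}
The kernel of $\mathcal L$ in $H^1(\R^2;\mathbb C)$ is the real span of $iQ$, $Q_x$ and $Q_y$.
\end{proposition}

From now on $Q$ stands for either sign of the ground state; the arguments are the same.

\begin{proposition}\label{p:Existence}
For small $\eps$ and for $\omega$ in a fixed neighbourhood of $1$, the map $\Phi_\eps$ has a zero
\[
\rho_\eps(\omega)=Q^\omega+\cO(\eps)\quad\text{in }\cX^1,
\]
which is bounded in $\cX^2$.
The profile $\eta_c=\eta[\rho_\eps(\omega)]$ is even in $x$ and in $y$, and $\|\eta_c\|_{\cY^r}\lesssim\eps$.
With \eqref{e:psi} it defines a solitary wave $u_c\in\bH^{s+1}$, which satisfies \eqref{e:Profile} at $\omega=1$.
\end{proposition}

\begin{proof}
We work in the subspace of $\cX^1$ on which $\hat\rho$ is real and even in $\zeta_2$. It corresponds to profiles that are even in $x$ and $y$, and it is preserved by all the maps above.
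We solve
\[
\rho+\ell_\eps(D)^{-1}\chi_\eps\big(\mathcal C_\eps(\chi_\eps\rho)+R_\eps(\chi_\eps\rho)\big)=0 .
\]
By \eqref{e:elleps}, the symbols of $\ell_\eps(D)^{-1}\chi_\eps$ and $\ell_0(D)^{-1}$ differ by $O(\eps\jp\zeta^{-1})$.
Moreover $I-\chi_\eps$ has norm $O(\eps)$ from $\cX^1$ to $\cX^0$.
By \eqref{e:Cubic}, the equation therefore has the form
\[
\rho-\tfrac{11}2\ell_0(D)^{-1}(|\rho|^2\rho)+\cO(\eps)=0\quad\text{in }\cX^1 .
\]
The derivative of the limiting map at $(Q,1)$ is $\ell_0(D)^{-1}\mathcal L$.
It differs from the identity by a compact operator, since on the Fourier side the difference consists of convolution with a Schwartz function followed by a decaying weight.
It is injective by Proposition \ref{p:Kernel}, because $iQ,Q_x,Q_y$ have imaginary Fourier transforms.
The implicit function theorem gives $\rho_\eps$.
The equation shows that $\rho_\eps=\chi_\eps\rho_\eps$ and that $\rho_\eps$ is bounded in $\cX^2$.
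The other claims follow from $\|\eta_2\|_{\cY^r}\lesssim\eps^2$ and Lemma \ref{l:DN}.
\end{proof}

The sign that causes the instability appears in the next result.

\begin{proposition}\label{p:Action}
The rescaled action $d_\eps(\omega)=\eps^{-2}\cJ(\eta_c)$ satisfies
\begin{equation}\label{e:Action}
d_\eps(\omega)=\omega\|Q\|_{L^2}^2-4\kappa_2\,\omega^{\frac32}\eps+O(\eps^2).
\end{equation}
The expansion may be differentiated twice in $\omega$ with error $O(\eps^{3/2})$.
In particular, at $\omega=1$,
\begin{equation}\label{e:Slope}
\eps^{-2}L(\partial_\omega\eta_c,\partial_\omega\eta_c)=-d_\eps''(1)=3\kappa_2\eps+O(\eps^{\frac32}).
\end{equation}
\end{proposition}

\begin{proof}
The functional $I_\eps$ is $\cO(1)$ on bounded subsets of $\chi_\eps\cX^1$, and $\rho_\eps$ is a critical point.
Hence $d_\eps(\omega)=I_\eps(\chi_\eps Q^\omega)+O(\eps^2)$.
Insert \eqref{e:elleps} and \eqref{e:q} into \eqref{e:Ired}.
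Since $Q^\omega$ is a Schwartz function, the remainders and the removal of $\chi_\eps$ cost $O(\eps^2)$.
The terms with $\ell_{\rm odd}$ and $q_{\rm lin}$ vanish, because $\widehat{Q^\omega}$ is even.
This leaves
\[
d_\eps(\omega)=(\ell_0(D)Q^\omega,Q^\omega)-\frac{11}4\int(Q^\omega)^4-4\eps\big\langle (Q^\omega)^2,m(D)(Q^\omega)^2\big\rangle+O(\eps^2).
\]
By scaling, the last pairing is $\kappa_2\omega^{3/2}$, and the sum of the first two terms is a multiple of $\omega$.
The derivative of that sum is $\|Q^\omega\|_{L^2}^2=\|Q\|_{L^2}^2$, since $Q^\omega$ is a critical point.
This proves \eqref{e:Action}.

The error $e(\omega)$ in \eqref{e:Action} is also $\cO(1)$, so it is bounded in $C^8$.
Interpolation gives $\|e\|_{C^2}\lesssim\|e\|_{C^0}^{3/4}\|e\|_{C^8}^{1/4}\lesssim\eps^{3/2}$.
Finally, $\cJ$ is affine in $\omega$, so $\eps^2d_\eps''=\jp{\partial_\omega\cJ'(\eta_c),\partial_\omega\eta_c}$, where $\partial_\omega\cJ'$ is taken at fixed $\eta$.
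Differentiating the profile equation gives $L\partial_\omega\eta_c=-\partial_\omega\cJ'(\eta_c)$, and \eqref{e:Slope} follows.
\end{proof}

Since $\mathcal E(u_c)=\eps^2d_\eps+2c^2d_\eps'$, this also gives the expansion of the energy stated in the introduction.

\section{Solving the eigenvalue problem}\label{s:Eigen}

In this section $\omega=1$ and $\rho=\rho_\eps(1)$.
We rescale the spectral parameter by
\begin{equation}\label{e:tau}
\lambda=\frac{\eps^2\tau}{2c},\qquad0<\tau\le1 .
\end{equation}

\subsection{Reduction of the pencil}
By \eqref{e:Nbound} with $r=p=2$, the derivative $dN_n(\eta)$ maps $H^2$ to $L^2$ with norm at most $C^n\|\eta\|_{2,1}^{n-1}$.
It is symmetric, so by duality and interpolation the same bound holds from $H^1$ to $H^{-1}$.
Thus $L=\ell(D)+O(\eps)$ as a form on $H^1$, and $L$ is uniformly coercive on $\Pi_2H^1$.

For $f\in\chi_\eps H^1$, let $Ef\in H^1$ be the unique function with
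\[
\Pi_1Ef=\iota f,\qquad\Pi_2LEf=0 .
\]
Then $\|Ef-\iota f\|_{H^1}\lesssim\eps\|f\|_{L^2}$.
Define a symmetric form and an antisymmetric form by
\[
S_0(f,g)=\frac{L(Ef,Eg)}{2\eps^2},\qquad\Omega(f,g)=\frac{\Gamma(Ef,Eg)}{4c}.
\]

\begin{lemma}\label{l:Forms}
For $f,g\in\chi_\eps H^1$,
\begin{align}
S_0(f,g)&=\big(\ell_\eps(D)f-\tfrac{11}2Q^2(2f+\bar f),g\big)+O(\eps)\|f\|_{H^1}\|g\|_{H^1},\label{e:S0}\\
\Omega(f,g)&=(-if,g)+O(\eps)\|f\|_{H^1}\|g\|_{H^1},\label{e:Omega}\\
\|Ef\|_{\mathcal V}&\lesssim\|f\|_{L^2}.\label{e:Low}
\end{align}
In particular, there are $c_0,C>0$ such that
\begin{equation}\label{e:Garding}
S_0(f,f)\ge c_0\|f\|_{H^1}^2-C\int Q^2|f|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Differentiating \eqref{e:eta2} shows that $E$ agrees on $\chi_\eps\cX^0$ with the derivative of $\rho\mapsto\eta[\rho]$. So on this dense subspace
\begin{equation}\label{e:Chain}
S_0(f,g)=(d\Phi_\eps(\rho)f,g).
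\end{equation}
On the other hand, with $L_{ij}=\Pi_iL\Pi_j$, we have $LEf=(L_{11}-L_{12}L_{22}^{-1}L_{21})\iota f$.
By the bounds on $dN_n$, this Schur complement is a power series in $\eta_1$ with values in the bounded operators on $\Pi_1L^2$.
Its terms of degree at least three have total norm $O(\eps^3)$, and the lower terms are identified by \eqref{e:Phired}.
Together with \eqref{e:Cubic} and $\rho=Q+O(\eps)$, this gives \eqref{e:S0}. The bound \eqref{e:Garding} follows because $\ell_\eps\approx\jp\zeta^2$.

By Lemma \ref{l:DN}, $B$ and $V$ are $O(\eps)$ in $\cY^2$, and $\Gamma$ differs by $O(\eps)$, as a form on $H^1$, from the multiplier $-2ic\xi_1/|\xi|$.
At $\xi=e_1+\eps\zeta$ this symbol is $-2ic+O(\eps|\zeta|)$, which gives \eqref{e:Omega}.

For \eqref{e:Low}, let $h=Ef$. Since $\|h\|_{H^1}\lesssim\|f\|_{L^2}$, only the frequencies $|\xi|\le\frac12$ matter.
There $Lh$ has vanishing Fourier transform, so $h$ has the same Fourier transform as
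\[
\Div\big(\mathbf S\nabla h-\mathbf v\,MTh\big)+\big[(\Div V)MTh-(\mathbf v\cdot\nabla B)h\big].
\]
The vector field has $L^2$ norm $O(\|h\|_{H^1})$.
The bracket has $L^1$ norm $O(\|h\|_{H^1})$, because $B$ and $V$ are bounded in $H^1$.
Since $|\xi|^{-1}$ is locally integrable in $\R^2$, \eqref{e:Low} follows.
\end{proof}

\begin{proposition}\label{p:Pencil}
There is a bilinear form $S_\tau$ on $\chi_\eps H^1$, continuous in $\tau\in(0,1]$, with
\begin{equation}\label{e:Stau}
S_\tau(f,g)=S_0(f,g)+\tau\Omega(f,g)+O(\eps^2\tau^2)\|f\|_{L^2}\|g\|_{L^2},
\end{equation}
such that \eqref{e:Pencil} has a nonzero solution in $\mathcal V$ whenever $S_\tau(f,\cdot)=0$ for some $f\ne0$.
\end{proposition}

\begin{proof}
By \eqref{e:Low}, each element of $\mathcal V$ is uniquely of the form $Ef+k$ with $k\in\Pi_2\mathcal V$.
Put $\|k\|_\lambda=\|k\|_{H^1}+\lambda\|k\|_{\dot H^{-1/2}}$.
Since $\Gamma$ is antisymmetric and $M$ is positive, $P_\lambda$ is uniformly bounded and coercive on $\Pi_2\mathcal V$ in this norm.
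Since $L(Ef,k)=0$, \eqref{e:Low} gives
\[
|P_\lambda(Ef,k)|+|P_\lambda(k,Ef)|\lesssim\lambda\|f\|_{L^2}\|k\|_\lambda .
\]
By the Lax-Milgram lemma there is a unique $k_f\in\Pi_2\mathcal V$ such that $P_\lambda(Ef+k_f,\cdot)$ vanishes on $\Pi_2\mathcal V$, and $\|k_f\|_\lambda\lesssim\lambda\|f\|_{L^2}$.
Define
\[
S_\tau(f,g)=\frac{P_\lambda(Ef+k_f,Eg)}{2\eps^2}.
\]
The terms $\lambda^2M(Ef,Eg)$ and $P_\lambda(k_f,Eg)$ are $O(\lambda^2)\|f\|_{L^2}\|g\|_{L^2}$, so \eqref{e:Stau} follows from \eqref{e:tau}.
\end{proof}

\subsection{The almost neutral directions}
We need the three envelopes
\[
f_0=i\rho+\eps\rho_x,\qquad f_1=\partial_\omega\rho_\eps(1),\qquad g_0=\rho_x .
\]
They correspond to a translation of the wave, a change of its velocity, and a translation of the envelope alone.
Let $Q_1=\partial_\omega Q^\omega|_{\omega=1}=\frac12(Q+\bx\cdot\nabla Q)$.
By Proposition \ref{p:Existence}, all three are bounded in $H^1$, and
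\begin{equation}\label{e:Rates}
\|f_0-iQ\|_{L^2}+\|f_1-Q_1\|_{L^2}+\|g_0-Q_x\|_{L^2}\lesssim\eps .
\end{equation}

\begin{lemma}\label{l:Neutral}
For all $g\in\chi_\eps H^1$,
\[
S_0(f_0,g)=0,\qquad S_0(f_1,g)=-\Omega(f_0,g),\qquad|S_0(g_0,g)|\lesssim\eps^2\|g\|_{H^1}.
\]
Moreover $\Omega(f_1,f_0)=\frac32\kappa_2\eps+O(\eps^{3/2})$.
\end{lemma}

\begin{proof}
We have $\Pi_1\partial_x\eta_c=\iota f_0$. By Lemma \ref{l:Identities}, $\partial_x\eta_c=Ef_0$ and the first identity holds.
The same lemma gives $L\partial_\omega\eta_c=-\frac{\eps^2}{2c}\Gamma Ef_0$.
Hence $\partial_\omega\eta_c=Ef_1+k$, where $k\in\Pi_2H^1$ and $\|k\|_{H^1}\lesssim\eps^2$.
Testing with $Eg$ gives the second identity.
Taking $g=f_1$ in it, we get
\[
\Omega(f_1,f_0)=S_0(f_1,f_1)=\frac{L(\partial_\omega\eta_c,\partial_\omega\eta_c)-L(k,k)}{2\eps^2},
\]
and the last claim follows from \eqref{e:Slope}.

Finally, $\ell_\eps(D)+\mathcal C_\eps$ commutes with translations and $\Phi_\eps(\rho)=0$. So \eqref{e:Phired} gives
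\[
d\Phi_\eps(\rho)\rho_x=-\partial_xR_\eps(\rho)+dR_\eps(\rho)\rho_x .
\]
This is $O(\eps^2)$ in $H^{-1}$, since $\rho_x$ is bounded in $\cX^0$. Now use \eqref{e:Chain}.
\end{proof}

All our forms are invariant under $y\mapsto-y$, so it is enough to consider functions that are even in $y$.
Let $H'$ be the space of such functions $f\in H^1(\R^2;\mathbb C)$ with $(f,iQ)=(f,Q_x)=0$, and let $H_\eps'=H'\cap\chi_\eps H^1$.
By \eqref{e:Rates}, the even part of $\chi_\eps H^1$ is the direct sum of $H_\eps'$ and the span of $f_0,g_0$.
Note that $f_1\in H_\eps'$, because $\hat f_1$ is real.

\begin{lemma}\label{l:Inverse}
For small $\eps$, the form $S_0$ is invertible on $H_\eps'$, with uniformly bounded inverse.
Suppose further that $F\in L^2$ is even in $y$ and orthogonal to $iQ$ and $Q_x$, and that $f_\eps\in H_\eps'$ satisfy
\[
S_0(f_\eps,g)=(F,g)+o(1)\|g\|_{H^1}\quad\text{for all }g\in H_\eps' .
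\]
Then $f_\eps$ converges weakly in $H^1$ to the unique $f\in H'$ with $\mathcal Lf=F$.
\end{lemma}

\begin{proof}
Assume first that $f_\eps$ is bounded, and let $f\in H'$ be a weak limit.
Functions with compactly supported Fourier transform are dense in $H'$.
Testing with them and using \eqref{e:S0}, we find that $\mathcal Lf-F$ vanishes on $H'$.
It also vanishes on $iQ$ and $Q_x$, so $\mathcal Lf=F$. Proposition \ref{p:Kernel} gives uniqueness.

If uniform invertibility failed, we would have such a sequence with $\|f_\eps\|_{H^1}=1$ and $F=0$.
It would tend weakly to zero, so $\int Q^2|f_\eps|^2\to0$, while $S_0(f_\eps,f_\eps)\to0$.
This contradicts \eqref{e:Garding}.
Uniform invertibility in turn shows that $f_\eps$ is always bounded.
\end{proof}

Two equations of this kind can be solved explicitly. From \eqref{e:NLS},
\[
\mathcal L(ixQ)=-2iQ_x,\qquad\mathcal L\Big(i\Big(x^2+\frac{y^2}2\Big)Q\Big)=-8iQ_1 .
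\]
Let $Q_2$ be $-\frac18(x^2+\frac{y^2}2)Q$ plus the multiple of $Q$ that makes it orthogonal to $Q$. Then $\mathcal L(iQ_2)=iQ_1$.
Differentiate in $\omega$ the identities $\int(Q^\omega)^2=\int Q^2$ and $\int(x^2+\frac{y^2}2)(Q^\omega)^2=\kappa_1/\omega$. This gives
\begin{equation}\label{e:Q12}
(Q_1,Q)=0,\qquad(Q_1,Q_2)=\frac{\kappa_1}{16}.
\end{equation}

\subsection{The determinant}

\begin{proof}[Proof of Theorem \ref{t:Linear}]
Let $\tau=\nu\sqrt\eps$, with $\nu$ in a compact subset of $(0,\infty)$.
The error in \eqref{e:Stau} is then $O(\eps^3)$, and Lemma \ref{l:Neutral} gives, for all $g$,
\begin{equation}\label{e:Two}
\begin{aligned}
S_\tau(f_0+\tau f_1,g)&=\tau^2\Omega(f_1,g)+O(\eps^3)\|g\|_{H^1},\\
S_\tau(g,f_0-\tau f_1)&=\tau^2\Omega(f_1,g)+O(\eps^3)\|g\|_{H^1}.
\end{aligned}
\end{equation}

Since $S_\tau=S_0+O(\tau)$, the form $S_\tau$ is uniformly invertible on $H_\eps'$.
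Hence there are unique $f_2,g_1\in H_\eps'$ such that
\[
f_*=f_0+\tau f_1+\tau^2f_2,\qquad g_*=g_0+\tau g_1
\]
satisfy $S_\tau(f_*,\cdot)=S_\tau(g_*,\cdot)=0$ on $H_\eps'$.
By \eqref{e:Two} and Lemma \ref{l:Neutral}, on $H_\eps'$ we have
\[
S_\tau(f_2,\cdot)=-\Omega(f_1,\cdot)+O(\eps^2),\qquad S_\tau(g_1,\cdot)=-\Omega(g_0,\cdot)+O(\eps^{\frac32}).
\]
So $f_2$ and $g_1$ are bounded. By \eqref{e:Omega}, \eqref{e:Rates} and Lemma \ref{l:Inverse},
\begin{equation}\label{e:Weak}
f_2\rightharpoonup iQ_2,\qquad g_1\rightharpoonup-\tfrac i2xQ\qquad\text{in }H^1\text{ as }\eps\to0 .
\end{equation}
A nontrivial combination of $f_*$ and $g_*$ lies in the kernel of $S_\tau$ as soon as
\[
\mathcal D_\eps(\nu)=S_\tau(f_*,f_0)S_\tau(g_*,g_0)-S_\tau(g_*,f_0)S_\tau(f_*,g_0)
\]
vanishes. This is a real continuous function of $\nu$. We compute its four entries.

Since $f_1\in H_\eps'$, we may replace $f_0$ by $f_0-\tau f_1$ in the second argument.
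Then \eqref{e:Two}, Lemma \ref{l:Neutral}, \eqref{e:Weak} and \eqref{e:Q12} give
\begin{align*}
S_\tau(f_*,f_0)&=\tau^2\big(\Omega(f_1,f_0)+\tau^2\Omega(f_1,f_2)\big)+O(\eps^3)\\
&=\eps^2\nu^2\Big(\frac32\kappa_2-\frac{\kappa_1}{16}\nu^2\Big)+o(\eps^2).
\end{align*}
Next, $\Omega(f_1,g_0)=O(\eps)$ by \eqref{e:Omega} and \eqref{e:Rates}, because $Q_1$ and $Q_x$ are real.
Also $\Omega(f_1,g_1)\to\frac12\int xQQ_1=0$. Therefore
\[
S_\tau(g_*,f_0)=\tau^2\big(\Omega(f_1,g_0)+\tau\Omega(f_1,g_1)\big)+O(\eps^3)=o(\eps^{\frac32}).
\]
For the other two entries we use $S_0(\cdot,g_0)=O(\eps^2)$. Since $\Omega(g_1,g_0)\to-\frac12\int xQQ_x=\frac14\|Q\|_{L^2}^2$,
\begin{align*}
S_\tau(g_*,g_0)&=\tau^2\Omega(g_1,g_0)+O(\eps^2)=\tfrac14\eps\nu^2\|Q\|_{L^2}^2+o(\eps),\\
S_\tau(f_*,g_0)&=\tau^2\Omega(f_1,g_0)+\tau^2S_\tau(f_2,g_0)+O(\eps^3)=O(\eps^{\frac32}).
\end{align*}

Altogether, for each $\nu>0$,
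\[
\lim_{\eps\to0}\eps^{-3}\mathcal D_\eps(\nu)=\frac{\|Q\|_{L^2}^2}{64}\,\nu^4\big(24\kappa_2-\kappa_1\nu^2\big).
\]
The limit changes sign at $\nu_*=\sqrt{24\kappa_2/\kappa_1}$.
By the intermediate value theorem, $\mathcal D_\eps$ has a zero $\nu_\eps$ for all small $\eps$, with $\nu_\eps\to\nu_*$.
Proposition \ref{p:Pencil} gives an eigenvalue $\lambda=\nu_\eps\eps^{5/2}/(2c)$, and $\nu_*/(2\sqrt2)=\sqrt{3\kappa_2/\kappa_1}$.
\end{proof}

\section{The passage to nonlinear instability}\label{s:Nonlinear}

We now fix $\eps$, and constants may depend on it.
Let $\lambda_0>0$ be the eigenvalue just found, and write $\cH''=\cH''(u_c):\bE\to\bE^*$.
We first record two properties of the Hessian.

\begin{lemma}\label{l:Hessian}
\begin{enumerate}
\item $\cH''=\mathcal Q-\mathcal K$, where $\mathcal Q$ is symmetric and coercive on $\bE$, and $\mathcal K$ is compact.
\item If $w$ stays bounded in $\bH^s$ and $\|w\|_\bE\to0$, then
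\begin{gather*}
\|\cH'(u_c+w)-\cH''w\|_{\bE^*}=o(\|w\|_\bE),\\
\cH(u_c+w)-\cH(u_c)=\tfrac12\jp{\cH''w,w}+o(\|w\|_\bE^2).
\end{gather*}
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\tilde\varphi=\varphi-MTh$, and write $h=Ef+k$ with $k\in\Pi_2H^1$.
By \eqref{e:Hessian},
\[
\jp{\cH''w,w}=2\eps^2S_0(f,f)+L(k,k)+\jp{G\tilde\varphi,\tilde\varphi}.
\]
The map $w\mapsto(f,k,\tilde\varphi)$ is an isomorphism from $\bE$ onto $\chi_\eps H^1\times\Pi_2H^1\times\dot H^{1/2}$.
So (1) follows from \eqref{e:Garding}, with $\mathcal K$ given by a multiple of $\int Q^2|f|^2$.

In (2), interpolation and $s>3$ give $\|w_1\|_{5/2,1}+\|\nabla w_2\|_{1,1}\to0$.
By Lemma \ref{l:DN}, the coefficients $B,V,\mathbf S$ at $u_c+\theta w$ converge in $W^{1,\infty}$ to those at $u_c$, and $G$ converges as an operator from $\dot H^{1/2}$ to $\dot H^{-1/2}$, uniformly for $0\le\theta\le1$.
Then \eqref{e:Hessian} shows that $\cH''(u_c+\theta w)\to\cH''$ in the norm of operators from $\bE$ to $\bE^*$.
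Both claims follow from Taylor's formula.
\end{proof}

\subsection{The linearized equation}
We use test functions in
\[
\mathbb D=\{F\in\bE^*:JF\in\bE\}=H^{\frac12}\times\big(H^1\cap\dot H^{-\frac12}\big),
\]
a space in which $C_c^\infty$ is dense.
On the complexified spaces, define
\[
\mathcal T(\lambda)=\lambda+\cH''J:\mathbb D\to\bE^* .
\]
Since $\cH''\nabla u_c=0$,
\begin{equation}\label{e:Transl}
\jp{\mathcal T(\lambda)F,\nabla u_c}=\lambda\jp{F,\nabla u_c}.
\end{equation}
The next lemma is of a type well known for linear Hamiltonian systems; see Lin-Zeng \cite{LZ}.

\begin{lemma}\label{l:Fredholm}
The operator $\mathcal T(\lambda)$ is invertible for all $\lambda$ in $\Re\lambda>0$ outside a discrete set.
There is a real $F_0\in\mathbb D\setminus\{0\}$ with $\mathcal T(\lambda_0)F_0=0$.
\end{lemma}

\begin{proof}
Equip $\bE^*$ with the inner product defined by $\mathcal Q^{-1}$.
Since $J$ is an antisymmetric Fourier multiplier taken on its maximal domain, $A=\mathcal QJ$ is skew-adjoint with domain $\mathbb D$.
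For $\Re\lambda>0$,
\[
\mathcal T(\lambda)=\big(I-\mathcal K\mathcal Q^{-1}A(\lambda+A)^{-1}\big)(\lambda+A).
\]
The first factor is an analytic family of compact perturbations of the identity.
As $\lambda\to+\infty$, the operator $A(\lambda+A)^{-1}$ and its adjoint tend strongly to zero, so this factor tends to $I$ in norm.
The analytic Fredholm theorem gives the first claim.

The eigenfunction of Theorem \ref{t:Linear} annihilates the range of $\mathcal T(\lambda_0)$.
This real operator has index zero, so it has a nontrivial real kernel.
\end{proof}

We fix $\mu\in(0,\lambda_0)$ such that $\mathcal T(\lambda)$ is invertible on the whole line $\Re\lambda=\mu$.
We also fix $Z_1,Z_2\in C_c^\infty$ with $\jp{Z_i,\partial_ju_c}=\delta_{ij}$.
By a \emph{modulated linear solution} on an interval we mean a weakly continuous $\bE$-valued function $v$, together with a measurable $\R^2$-valued function $\alpha$, such that
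\[
\|v(t)\|_\bE+|\alpha(t)|\lesssim e^{\mu t},\qquad\jp{Z_i,v(t)}=0,
\]
and, in the sense of distributions,
\begin{equation}\label{e:WeakLin}
\frac d{dt}\jp{F,v}=-\jp{\cH''JF,v}+\alpha\cdot\jp{F,\nabla u_c}\qquad\text{for all }F\in\mathbb D .
\end{equation}

\begin{lemma}\label{l:Liouville}
\begin{enumerate}
\item A modulated linear solution on $[0,\infty)$ satisfies $\jp{F_0,v(0)}=0$.
\item A modulated linear solution on $\R$ satisfies $v\equiv0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:Transl}, $\jp{F_0,\nabla u_c}=0$.
So \eqref{e:WeakLin} gives $\jp{F_0,v(t)}=e^{\lambda_0t}\jp{F_0,v(0)}$, and (1) follows from $\mu<\lambda_0$.

For (2), take $F_*\in\bE^*$ with $\jp{F_*,\nabla u_c}=0$, take $\beta\in C_c^\infty(\R)$, and set
\[
F(t)=\int e^{-(\mu+i\varsigma)t}\beta(\varsigma)\,\mathcal T(\mu+i\varsigma)^{-1}F_*\,d\varsigma,\qquad b(t)=\int e^{-i\varsigma t}\beta(\varsigma)\,d\varsigma .
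\]
Then $e^{\mu t}F(t)$ is a $\mathbb D$-valued Schwartz function, and $-F'+\cH''JF=e^{-\mu t}b(t)F_*$.
By \eqref{e:Transl}, $\jp{F(t),\nabla u_c}=0$.
Integrating $\frac d{dt}\jp{F(t),v(t)}$ over $\R$ gives
\[
\int b(t)\,e^{-\mu t}\jp{F_*,v(t)}\,dt=0 .
\]
As $\beta$ is arbitrary, the bounded continuous function $e^{-\mu t}\jp{F_*,v(t)}$ has zero Fourier transform, so it vanishes.
As $F_*$ is arbitrary, $v(t)$ lies in the span of $\partial_xu_c$ and $\partial_yu_c$.
The conditions $\jp{Z_i,v(t)}=0$ then force $v(t)=0$.
\end{proof}

\subsection{The compactness argument}

\begin{proof}[Proof of Theorem \ref{t:Nonlinear}]
The functionals $F_0,Z_1,Z_2$ are linearly independent, because $F_0\neq0$ and $\jp{F_0,\nabla u_c}=0$.
Choose $w^0\in C_c^\infty$ with $\jp{F_0,w^0}=1$ and $\jp{Z_i,w^0}=0$.

Suppose the conclusion fails for some $R$.
Then there are $\delta_n\to0$ such that the solutions $u_n$ with data $u_c+\delta_nw^0$ stay bounded by $R$ in $\bH^s$, and stay within $1/n$ of the translates of $u_c$ in $\bE$.
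By the continuation property recalled in the introduction, they exist for all $t\ge0$.

\emph{Step 1: modulation.}
The implicit function theorem gives $C^1$ functions $X_n(t)$, with $X_n(0)=0$, such that
\[
w_n(t)=u_n(t,\cdot+X_n(t))-u_c
\]
satisfies $\jp{Z_i,w_n(t)}=0$ and $\sup_t\|w_n(t)\|_\bE\to0$.
With $\alpha_n=\dot X_n-ce_1$,
\[
\partial_tw_n=J\cH'(u_c+w_n)+\alpha_n\cdot\nabla(u_c+w_n).
\]
Testing with $Z_i$ and using Lemma \ref{l:Hessian}, we get $|\alpha_n|\lesssim\|w_n\|_\bE$.
Hence, for each $F\in C_c^\infty$,
\begin{equation}\label{e:Approx}
\frac d{dt}\jp{F,w_n}=-\jp{\cH''JF,w_n}+\alpha_n\cdot\jp{F,\nabla u_c}+o(1)\|w_n\|_\bE,
\end{equation}
uniformly in $t$.
The functional $\cH$ is conserved and translation invariant, so Lemma \ref{l:Hessian} also gives
\begin{equation}\label{e:Conserved}
|\jp{\cH''w_n(t),w_n(t)}|\le C\delta_n^2+o(1)\|w_n(t)\|_\bE^2 .
\end{equation}
Let
\[
m_n=\max_{t\ge0}e^{-\mu t}\|w_n(t)\|_\bE,
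\]
and let $t_n$ be a time at which the maximum is attained.

\emph{Step 2: $m_n/\delta_n\to\infty$.}
Otherwise, along a subsequence, $w_n/\delta_n$ and $\alpha_n/\delta_n$ are bounded by $Ce^{\mu t}$.
By \eqref{e:Approx}, the functions $\jp{F,w_n/\delta_n}$ are locally equi-Lipschitz for each $F\in C_c^\infty$.
Along a further subsequence, $w_n(t)/\delta_n$ converges weakly in $\bE$ for every $t\geq0$, and $\alpha_n/\delta_n$ converges weak-$*$ on bounded intervals.
The limit satisfies \eqref{e:WeakLin} for $F\in C_c^\infty$, and then for $F\in\mathbb D$ by density.
It is a modulated linear solution on $[0,\infty)$ with $v(0)=w^0$, which contradicts Lemma \ref{l:Liouville}(1).

\emph{Step 3: a nonzero solution on the whole line.}
For $t\ge-t_n$, put
\[
v_n(t)=\frac{w_n(t_n+t)}{\|w_n(t_n)\|_\bE},
\]
and rescale $\alpha_n$ in the same way. Extend both by zero to $t<-t_n$.
By the choice of $t_n$, we have $\|v_n(t)\|_\bE\le e^{\mu t}$ on $\R$.
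Since $\|w_n(t_n)\|_\bE\ge m_n$, the jump of $v_n$ at $-t_n$ has size $O(\delta_n/m_n)$, which tends to zero.
As in Step 2, a subsequence converges to a modulated linear solution $v$ on $\R$.

We have $\|v_n(0)\|_\bE=1$, while $\jp{\cH''v_n(0),v_n(0)}\to0$ by \eqref{e:Conserved} and Step 2.
Since $\mathcal K$ is compact and $\mathcal Q$ is coercive,
\[
\jp{\mathcal Kv(0),v(0)}=\lim_{n\to\infty}\jp{\mathcal Qv_n(0),v_n(0)}>0 .
\]
Thus $v(0)\ne0$, which contradicts Lemma \ref{l:Liouville}(2).

This proves the alternative in the theorem.
Orbital instability in $\bH^s$ follows by taking $R=\|u_c\|_{\bH^s}+1$, since $\bH^s$ embeds in $\bE$.
\end{proof}

\end{document}
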